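\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newtheorem*{xrem}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bu}{\mathbf u}
\newcommand{\cL}{\mathcal L}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator*{\osc}{osc}

\title{Existence and uniqueness of axially symmetric bodies with maximal critical Mach number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask which body of revolution, of given length and thickness, can travel fastest through a polytropic gas without creating a supersonic region. Gilbarg and Shiffman showed in 1954 that the answer is given by a cavity flow with a sonic free boundary, provided that such a flow exists. The governing equation degenerates along the whole free boundary. We prove that this flow exists and is unique for every subsonic speed at infinity. The body is convex and $C^1$, and consists of two flat discs joined by a sonic stream surface. The velocity is continuous up to the body and subsonic off that surface. The body contains every body of revolution in the same slab whose flow is nowhere supersonic. Consequently, for each thickness ratio, and for each volume, exactly one body maximizes the critical Mach number. The proof combines the variational method for quasilinear Bernoulli problems with estimates that are uniform up to the sonic speed.
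\end{abstract}

\section{Introduction}

A body in steady flight produces no shock waves as long as the gas around it is nowhere supersonic. The largest flight Mach number with this property is the critical Mach number of the body. How large it can be under geometric constraints is a classical question of aerodynamic design. For background on subsonic flows and on free streamlines we refer to Bers \cite{Be} and to Birkhoff and Zarantonello \cite{BZ}.

Gilbarg and Shiffman \cite{GS} found the structure of the best body by a comparison argument. It has flat front and rear faces, joined by a stream surface on which the gas moves exactly at the speed of sound. In other words, it is a Riabouchinsky cavity with a sonic free boundary. Their argument presupposes that this cavity flow exists. In the plane the hodograph transformation makes the problem linear, and the profiles were calculated in \cite{Fi,SKC}. For bodies of revolution the hodograph equation remains nonlinear. Kraiko \cite{Kr} extended the structure theory to other constraints, and the shapes have been computed numerically \cite{ZK}, but we know of no existence proof. This leaves the following question.
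\begin{quote}
\emph{Does the axially symmetric cavity flow with sonic free boundary exist, and is the largest critical Mach number attained?}
\end{quote}

Incompressible axially symmetric cavities were constructed by Garabedian, Lewy and Schiffer \cite{GLS}; see \cite{LLWX} for recent progress on infinite cavities. Alt, Caffarelli and Friedman \cite{ACF1,ACF2} developed a variational method for compressible jets and cavities. Cheng, Du and Zhang \cite{CDZ} adapted it to axially symmetric impinging jets, and flows with vorticity are treated in \cite{LSTX,Li}. In these compressible results the speed on the free boundary is strictly subsonic, and the estimates are lost as it becomes sonic. Sonic free boundaries have been studied for jets and nozzles, by Ovsiannikov \cite{Ov} and by Wang and Xin \cite{WX} in the plane, and by the energy methods of Antontsev (see \cite{ADS}). Compensated compactness \cite{CDSW,XX} yields weak subsonic-sonic limits in fixed domains, but gives no boundary values for the speed.

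In this paper we answer the question affirmatively, for all thickness ratios and all adiabatic exponents.

\subsection{Formulation of the physical problem}

Steady irrotational flow of a polytropic gas with exponent $\gamma>1$ is governed by
\begin{equation}\label{euler}
\dv(\rho\bu)=0,\qquad \nabla\times\bu=0,\qquad c^2=\rho^{\gamma-1}=\frac{\gamma+1-(\gamma-1)q^2}{2}.
\end{equation}
Here $q=|\bu|$, $c$ is the sound speed, and the units are such that the critical speed and the critical density equal $1$. Thus $q\le c$ if and only if $q\le1$. In this range $c\geq1$ and $1\le\rho\le\rho_0:=\rho(0)$. The mass flux $j(q)=q\rho(q)$ is an increasing bijection of $[0,1]$, and we denote its inverse by $Q$.

Let $x$ be the coordinate along the axis and $r$ the distance from the axis. We identify axially symmetric sets and functions with their meridian sections, and write $X$ for a point of either. A flow without swirl has axial and radial velocities $(u,v)$ and a stream function $\psi$ with
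$$\psi_r=r\rho u,\qquad \psi_x=-r\rho v.$$
If $q\le 1$, then \eqref{euler} becomes
\begin{equation}\label{eq}
\dv V[\psi]=0,\qquad V[\psi]=(-v,u)=Q\Big(\frac{|\nabla\psi|}{r}\Big)\frac{\nabla\psi}{|\nabla\psi|},
\end{equation}
where the divergence is taken in the $(x,r)$-plane.

A \emph{body} is a compact connected axially symmetric set $K\subset\R^3$ which meets the axis and has connected complement. No smoothness is assumed. We put $\Omega=\{r>0\}\setminus K$. For a speed $U\in(0,1)$ at infinity we write $J=j(U)$ and $\psi_\infty=Jr^2/2$.

\begin{defin}\label{def1}
A \emph{subsonic-sonic flow past $K$ with speed $U$} is a locally Lipschitz function $\psi$ on $\{r\ge0\}$ which vanishes on $K$ and on the axis, satisfies $|\nabla\psi|\le r$, solves \eqref{eq} weakly in $\Omega$, and has $\bu\to Ue_x$ at infinity. The \emph{critical speed} $U_{cr}(K)$ is the supremum of the speeds for which such a flow exists (zero if there is none). The \emph{critical Mach number} is $U_{cr}/c(U_{cr})$.
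\end{defin}

The Mach number is an increasing function of the speed, so we work with $U_{cr}$. The problem is invariant under dilations, and we normalize the length to be $2$.

\begin{defin}\label{def2}
{\bf The free boundary problem (FBP).} Given $U\in(0,1)$, find a body
$$K=\{|x|\le1,\ r\le f(x)\},\qquad f\in C([-1,1])\cap C^1((-1,1)),\quad f>0\ \text{in }(-1,1),$$
and a subsonic-sonic flow $\psi$ past $K$ with speed $U$, such that $\bu$ is continuous in $\Omega\cup\Gamma$ and
$$q<1\ \text{ in }\Omega,\qquad q=1\ \text{ on }\Gamma:=\{r=f(x),\ |x|<1\}.$$
\end{defin}

We call the discs $\{x=\pm1,\ r<f(\pm1)\}$ the \emph{faces} of $K$, and their rims the \emph{edges}. Their radii are not prescribed.

\subsection{Main results}

\begin{thm}\label{the1}
For every $\gamma>1$ and $U\in(0,1)$ the FBP has exactly one solution $(K_U,\psi_U)$. Moreover:

(1) $f$ is even and concave, $f(\pm1)>0$, and $\Gamma$ leaves the faces tangentially, so that $\partial K_U$ is a $C^1$ surface;

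(2) $f\in C^{1,1}_{loc}((-1,1))$, and the curvature of $\Gamma$ is bounded below by a positive constant;

(3) $\bu$ is analytic outside $K_U$ and continuous up to $\partial K_U$, and the sonic set is exactly $\overline\Gamma$. Near each point of $\Gamma$, $1-q$ is comparable to the distance from $\Gamma$.
\end{thm}

Let $h(U)$ be the largest radius of $K_U$. It is also the ratio of diameter to length.

\begin{thm}\label{the2}
(1) If a body $K\subset\{|x|\le1\}$ admits a subsonic-sonic flow with speed $U'\ge U$, then $K\subset K_U$.

(2) $K_U$ admits a subsonic-sonic flow with speed $U'$ if and only if $U'\le U$. In particular $U_{cr}(K_U)=U$.

(3) The radius $h(U)$ and the volume of $K_U$ are continuous, strictly decreasing bijections from $(0,1)$ onto $(0,\infty)$.

(4) Let $h>0$. Among all bodies in $\{|x|\le1\}$ whose largest radius is at least $h$, the critical Mach number is maximized by exactly one body, namely $K_U$ with $h(U)=h$. The same holds with the volume in place of the radius.
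\end{thm}

\begin{xrem}
Definition \ref{def1} includes every classical subsonic flow past a body of revolution, so the bounds in Theorem \ref{the2} apply to these. We make no claim about competitors without axial symmetry, or about regularity of $\Gamma$ beyond $C^{1,1}$.
\end{xrem}

We start from the method of \cite{ACF2,CDZ}. We truncate the density, minimize a functional renormalized by the flow at infinity, order the minimizers by taking maxima and minima, and remove the truncation by a maximum principle for the speed. This gives cavities with speed $\lambda<1$ on the free boundary. There are three difficulties in reaching $\lambda=1$.

The first is that the limit could be sonic inside the fluid. We use that $q^2$ is a subsolution of an operator with no lower order terms. Affine functions are then barriers, however degenerate the operator may be.

The second is that the regularity theory of \cite{ACF1} is not uniform in $\lambda$. We show instead that the total curvature of the convex body controls the $H^1$ norm of the momentum $\rho\bu$. The Courant--Lebesgue argument then gives a uniform modulus of continuity for $\bu$. This classical two-dimensional device has been used for other degenerate functionals, for instance in \cite{DS}.

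The third is that the usual Hopf lemma, on which the comparison method of \cite{Gi,GS} rests, does not apply at a sonic boundary. We observe that the difference of two stream functions is a supersolution of a Neumann problem there, and apply Moser's logarithmic estimate with a cut-off adapted to the flow.

Section 2 sets up the variational problem. Section 3 contains the uniform estimates. In Section 4 we solve the FBP and prove the comparison theorem. Section 5 studies the dependence on $U$, and Section 6 completes the proofs.

\section{Mathematical setting on the FBP}

\subsection{Stream function setting}

Since $Q'\ge1/\rho_0$ and $Q(m)\ge m/\rho_0$, any two stream functions with $q\le1$ satisfy
\begin{equation}\label{mono}
(V[\psi]-V[\psi_*])\cdot\nabla(\psi-\psi_*)\ge\frac{|\nabla(\psi-\psi_*)|^2}{\rho_0r}.
\end{equation}
If one of the two speeds is at most $1-\delta$, then also
\begin{equation}\label{lip}
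|V[\psi]-V[\psi_*]|\le C_\delta\,|\nabla(\psi-\psi_*)|/r.
\end{equation}

We record some identities for smooth subsonic flows. Write $\bu=\nabla\phi$, use Cartesian indices in $\R^3$, and put
$$A_{ik}=\frac{\partial(\rho\phi_i)}{\partial\phi_k},\qquad \cQ=A_{ik}\phi_{li}\phi_{lk}\geq0,\qquad \cL=(c^2\delta_{ik}-\phi_i\phi_k)\partial_{ik}.$$
The equation $\dv(\rho\nabla\phi)=0$ is invariant under translations and dilations. Hence
\begin{equation}\label{lin}
\dv(A\nabla\zeta)=0\quad\text{for }\zeta=\phi_l\ \text{ and }\ \zeta=(X-\xi e_x)\cdot\nabla\phi-\phi,\quad \xi\in\R,
\end{equation}
and $P=q^2/2$ satisfies
\begin{equation}\label{boch}
\dv(A\nabla P)=\cQ .
\end{equation}
On the surface of a body, let $n$ be the normal pointing into the fluid, and let $\kappa$ be the curvature of the meridian, positive where the body is convex. There
\begin{equation}\label{bdry}
An=\rho n,\qquad \partial_nP=-\kappa q^2 .
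\end{equation}
Formulas \eqref{lin}--\eqref{bdry} hold for any density function with $A>0$.

For the polytropic gas, applying $\nabla\phi\cdot\nabla$ to $\cL\phi=0$ gives
$$\cL P=(c^2\delta_{ik}-\phi_i\phi_k)\phi_{li}\phi_{lk}+\frac{\gamma-1}{c^2}(\nabla\phi\cdot\nabla P)^2+2|\nabla P|^2 .$$
In the orthonormal frame formed by the flow direction $\tau$, the meridian normal $n$ and the azimuthal direction $\vartheta$, the nonzero entries of $D^2\phi$ are
$$\phi_{\tau\tau}=q_\tau,\quad \phi_{\tau n}=q_n,\quad \phi_{\vartheta\vartheta}=v/r,\quad \phi_{nn}=-(1-q^2/c^2)q_\tau-v/r .$$
Therefore $\cL q^2\ge0$ everywhere, and where $q>0$ and $r>0$,
\begin{equation}\label{Lq}
2v^2/r^2\le\cL q^2\le C(\gamma)\big(|\nabla q|^2+r^{-2}\big).
\end{equation}
Finally, \eqref{eq} has the nondivergence form
\begin{equation}\label{nondiv}
(c^2-u^2)\psi_{xx}-2uv\psi_{xr}+(c^2-v^2)\psi_{rr}=c^2\psi_r/r,
\end{equation}
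that is, $\cL\psi=2c^2\psi_r/r$.

The next lemma is a weak form of the asymptotics in \cite{FG}.

\begin{lem}\label{far}
Every subsonic-sonic flow satisfies $\psi-\psi_\infty\to0$ at infinity, and $\psi>0$ in $\Omega$.
\end{lem}

\begin{proof}
Outside a large ball the flow is uniformly subsonic. There $\phi$ is a Lipschitz weak solution off the axis, hence also across the axis, which has zero capacity. So $\phi$ is smooth, and scaled interior estimates give $|X||D^2\phi|\to0$.

The function $w=\psi/r^2$ tends to $J/2$, and $w_x=-\rho v/r=o(|X|^{-1})$. Regard $w$ as a smooth function of $(x,y)\in\R\times\R^4$ with $r=|y|$. By \eqref{nondiv}, $\mathcal Mw=0$, where
$$\mathcal M=(c^2-u^2)\partial_{xx}-2uv\partial_{xr}+(c^2-v^2)\partial_{rr}+\frac{3c^2-4v^2}{r}\partial_r+\Big(\frac{4u}\rho-\frac{2w}{\rho^2}\Big)w_x\partial_x .$$
As an operator in $\R^5$, the principal part of $\mathcal M$ tends to $c(U)^2(\beta^2\partial_{xx}+\Delta_y)$, where $\beta^2=1-U^2/c(U)^2$. This limit maps $G=(x^2+\beta^2r^2)^{-5/4}$ to a negative multiple of $(x^2+\beta^2r^2)^{-9/4}$. Hence $\mathcal MG<0$ for large $|X|$, and the maximum principle gives $|w-J/2|\le CG$. This proves the first claim.

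Testing \eqref{eq} with $(-\psi-\varepsilon)_+$ now gives $\psi\ge0$. Since $\dv(\nabla\psi/(r\rho))=0$ with $1\le\rho\le\rho_0$, and $\Omega$ is connected, Harnack's inequality gives $\psi>0$.
\end{proof}

\subsection{Variational approach}

Fix a compact interval $I\subset(0,1)$ and a number $\lambda_0\in(\max I,1)$. Let $U\in I$ and $\lambda\in[\lambda_0,1)$. Until the end of Section 3, $C$ denotes positive constants depending only on $\gamma$, $I$ and $\lambda_0$. Constants which may also depend on $\lambda$ are written $C_\lambda$.

Choose a smooth positive nonincreasing function $\tilde\rho$ on $[0,\infty)$, constant on $[1,\infty)$, with
$$\tilde\rho(m^2)=\rho(Q(m))\quad\text{for }0\le m\le j\big(\tfrac{1+\lambda}2\big).$$
For $p\in\R^2$ put
$$F(p)=\int_0^{|p|}\frac{m\,dm}{\tilde\rho(m^2)},\qquad D(p)=F(p)-F(p_\infty)-U(p_2-J),\qquad p_\infty=(0,J).$$
The eigenvalues of $D^2F$ lie in $[1/\rho_0,C_\lambda]$. With $H(q)=\int_0^qj$ we have
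\begin{equation}\label{D}
D(p)\ge\frac{|p-p_\infty|^2}{2\rho_0},\qquad D(0)=H(U).
\end{equation}
Let $E=\{|x|<1\}$, let $\vol S=\int_Sr\,dxdr$, and put
$$\|\psi\|^2=\int_{r>0}\frac{|\nabla(\psi-\psi_\infty)|^2}{r}\,dxdr=\frac1{2\pi}\int_{\R^3}|\rho\bu-Je_x|^2 .$$

{\bf The variational problem $(P_{U,\lambda})$.} Minimize
$$\cJ_E(\psi)=\int_{r>0}rD\Big(\frac{\nabla\psi}r\Big)dxdr-H(\lambda)\vol\big(E\cap\{\psi=0\}\big)$$
among all $\psi\in H^1_{loc}(\{r>0\})$ with $0\le\psi\le\psi_\infty$ and $\|\psi\|<\infty$.

The term $U\psi_r$ is a null Lagrangian, and truncating a compactly supported perturbation at $0$ and at $\psi_\infty$ does not increase the first integral. So every minimizer is a local minimizer in $\{r>0\}$ of
\begin{equation}\label{acf}
\int rF(\nabla\psi/r)+H(\lambda)\,r\,\chi_{E\cap\{\psi>0\}}\,dxdr .
\end{equation}
Its Euler--Lagrange equation is \eqref{eq} with the density $\tilde\rho$. We call this the truncated equation, and we define $\bu$ by means of $\tilde\rho$ until the truncation is removed.

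We use the following local results of Alt, Caffarelli and Friedman \cite{ACF1,ACF2}; see also \cite[Section 2.3]{CDZ}.

\begin{prop}\label{local}
Let $\psi\ge0$ be a local minimizer of \eqref{acf}.

(1) $\psi$ is locally Lipschitz and is a smooth solution of the truncated equation in $\{\psi>0\}$. At almost every $X_0=(x_0,r_0)$,
$$|\nabla\psi(X_0)|\le C_\lambda\Big(r_0+r_0^{-1}\sup_{B_{r_0/2}(X_0)}\psi\Big).$$

(2) In $E\cap\{r>0\}$ the set $\partial\{\psi>0\}$ is locally an analytic curve. The function $\psi$ is smooth up to it from the positive side, and $q=\lambda$ on it.
\end{prop}

The proof of (1) uses only the upper bound for the coefficient of $\chi_{\{\psi>0\}}$, so (1) also holds across $\partial E$.

\subsection{Existence and fundamental properties of the minimizer}

\begin{lem}\label{exist}
The problem $(P_{U,\lambda})$ has a pointwise least minimizer $\psi=\psi_{U,\lambda}$. It is even in $x$, and $\|\psi\|\le C$. The closure of its zero set in $\{r>0\}$ is
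$$K=K_{U,\lambda}=\{|x|\le1,\ r\le f(x)\},$$
where $f$ is even and continuous on $[-1,1]$, and positive and analytic in $(-1,1)$. Moreover $C^{-1}\le\max f\le C$.
\end{lem}

\begin{proof}
{\bf Step 1. Existence.} Let $\psi$ be admissible and $g=\psi_\infty-\psi$. Let $S$ be the set of those $r$ for which the line at height $r$ meets $\{\psi=0\}$. Hardy's inequality gives $\int g^2r^{-3}\le\int g_r^2r^{-1}$. Hence
\begin{equation}\label{hardy}
\frac{J^2}4\int_Sr^2dr\le\int_0^\infty\frac{\sup_xg^2}{r^2}\,dr\le2\int\frac{|gg_x|}{r^2}\,dxdr\le\|\psi\|^2 .
\end{equation}
So the part of $E\cap\{\psi=0\}$ in $\{r>R\}$ has volume at most $8\|\psi\|^2/(J^2R)$. With $R$ large, \eqref{D} gives $\cJ_E\ge\|\psi\|^2/C-C$. The same tail bound shows that $\cJ_E$ is lower semicontinuous along a.e.\ convergent sequences with bounded $\|\cdot\|$. Thus minimizers exist and form a compact set in $L^1_{loc}$. Since $\cJ_E(\psi_\infty)=0$, they satisfy $\|\psi\|\le C$.

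{\bf Step 2. Ordering.} For a slab $E'\subset E$ and admissible $\psi,\psi'$,
\begin{equation}\label{lattice}
\cJ_E(\min\{\psi,\psi'\})+\cJ_{E'}(\max\{\psi,\psi'\})\le\cJ_E(\psi)+\cJ_{E'}(\psi').
\end{equation}
With $E'=E$ this shows that the minimum of two minimizers is a minimizer. So a minimizer $\psi$ with the smallest value of $\int e^{-|X|}\psi$ lies below all the others. In particular it is even in $x$.

For $|\xi|\le1$ and $0<t<1$ let $T(X)=\xi e_x+t(X-\xi e_x)$. Then $\psi'=t^2\psi\circ T^{-1}$ minimizes $\cJ_{T(E)}$, and $T(E)\subset E$. By \eqref{lattice}, $\min\{\psi,\psi'\}$ minimizes $\cJ_E$, so $\psi\le\psi'$. Hence $T(K)\subset K$. That is, $K$ is star-shaped with respect to each point $\xi e_x$ with $|\xi|\le1$.

In $\{|x|>1\}$ the function $\psi$ solves the truncated equation without constraint, so it is positive there. Therefore $K$ has the stated form, with $f$ bounded by \eqref{hardy}. Furthermore $f(x)/(1+x)$ is nonincreasing and $f(x)/(1-x)$ is nondecreasing. As $K$ is closed, $f$ is continuous on $[-1,1]$. It is also locally Lipschitz in $(-1,1)$, and is either positive there or identically zero.

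{\bf Step 3. The cavity is not empty.} Let $k(x)=(1-x^2)_+$, and let $\eta(r)$ be a cut-off equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Take
$$\psi_\varepsilon=\tfrac J2\big(r^2-\varepsilon^2k(x)^2\eta(r)\big)_+ .$$
Its zero set is $\{r\le\varepsilon k\}$. Outside this set $|\nabla\psi_\varepsilon/r-p_\infty|\le C\varepsilon^2k/r\le C\varepsilon$. By \eqref{D},
$$\cJ_E(\psi_\varepsilon)\le-\big(H(\lambda)-H(U)\big)\varepsilon^2/C+C\varepsilon^4|\log\varepsilon| .$$
Hence $\min\cJ_E\le-1/C$, and $\vol K\ge1/C$. The analyticity of $f$ follows from Proposition \ref{local}.
\end{proof}

We write $\Gamma$ for the graph of $f$ over $(-1,1)$, and $b=f(\pm1)$. At this stage $b$ might vanish, in which case the edges are two points.

Since $\psi\le\psi_\infty$, Proposition \ref{local} gives $q\le C_\lambda$. The truncated equation is uniformly elliptic. So $\phi$ is smooth across the axis outside $K$ and, by even reflection, up to the faces. Interior estimates and $\|\psi\|<\infty$ give $\bu\to Ue_x$ at infinity.

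\section{The free boundary of the minimizer}

\subsection{Subsonicity and convexity}

We shall use the following maximum principle, which ignores the edges.

\begin{lem}\label{mp}
Let $G$ be a bounded piecewise smooth domain in $\R^3\setminus K$. Let $\zeta$ be bounded, smooth in $\overline G$ away from the edges, and satisfy $\dv(A\nabla\zeta)\ge0$. Suppose that at each point of $\partial G$ off the edges either $\zeta\le M$, or the point lies in a face and $\zeta_x=0$. Suppose also that the first alternative holds on a nonempty open part of $\partial G$. Then $\zeta\le M$ in $G$.
\end{lem}

\begin{proof}
Test with $\eta^2(\zeta-M)_+$, where $\eta$ vanishes near the edges. There is no boundary term, by \eqref{bdry}. So
$$\int\eta^2|\nabla(\zeta-M)_+|^2\le C_\lambda\sup(\zeta-M)_+^2\int|\nabla\eta|^2 .$$
The edges have zero capacity, so we may let $\eta\to1$ with $\int|\nabla\eta|^2\to0$.
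\end{proof}

\begin{lem}\label{subsonic}
We have $q\le\lambda$, so that $\psi$ solves the original equation \eqref{eq}. The body $K$ is convex, and $B_{1/C}\subset K\subset B_C$.
\end{lem}

\begin{proof}
We have $q=\lambda$ on $\Gamma$ and $q<\lambda$ near infinity, and $P_x=0$ on the faces by \eqref{bdry}. By \eqref{boch} and Lemma \ref{mp}, $q\le\lambda$. Thus $\partial_nP\le0$ on $\Gamma$, and $\kappa\ge0$ by \eqref{bdry}. So $f$ is concave and even, with $C^{-1}\le f(0)\le C$.
\end{proof}

\subsection{Estimates up to the sonic speed}

We need the following special case of Savin's theorem on small perturbation solutions \cite[Theorem 1.1]{Sa}. Let $a_{ik}(p)$ be smooth and uniformly elliptic for $|p|\le\delta_0$. Then for each $\delta>0$ there is $\varepsilon>0$ such that every $C^2$ solution of $a_{ik}(\nabla w)w_{ik}=0$ in $B_1$ with $|w|\le\varepsilon$ satisfies $|\nabla w|\le\delta$ in $B_{1/2}$. The number $\varepsilon$ depends only on $\delta$, $\delta_0$ and the ellipticity and $C^2$ bounds of the coefficients.

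\begin{lem}\label{interior}
Let $K\subset B_C$ be a convex body, and let $\psi$ be a smooth flow past $K$ with speed $U\in I$, with $q\le\lambda$ and $\|\psi\|\le C$. Then $\bu\to Ue_x$ at infinity, uniformly over all such flows, and
\begin{equation}\label{hull}
\sigma:=\lambda^2-q^2\ge C^{-1}\min\{1,\dist(X,K)\}.
\end{equation}
\end{lem}

\begin{proof}
For $|X_0|=2R$ large, put $w(Y)=R^{-1}(\ph{}\phi(X_0+RY)-\phi(X_0))-UY_1$ for $Y\in B_1$. Then $|\nabla w|\le2$, and the mean of $|\rho\bu-Je_x|^2$ over $B_R(X_0)$ is at most $CR^{-3}$. For $q\le1$ the velocity is a uniformly continuous function of $\rho\bu$. Hence $\nabla w\to0$ in $L^2$ and $w\to0$ in $L^\infty$ as $R\to\infty$, uniformly over the flows. Savin's theorem gives the first claim.

In particular there is $R\le C$ with $K\subset B_{R/2}$ and $\sigma\ge1/C$ outside $B_R$. For $X_0\in B_R\setminus K$, choose an affine function $\ell$ with $|\nabla\ell|=1$, $\ell\le0$ on $K$, and $\ell(X_0)=\dist(X_0,K)$. We have $\cL\sigma\le0=\cL\ell$ and $\sigma\ge0$. The maximum principle in $B_R\setminus K$ gives $\sigma\ge\ell/C$.
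\end{proof}

We return to the minimizer. The next lemma is the main estimate of the paper.

\begin{lem}\label{cont}
There is a function $\omega$, depending only on $\gamma$, $I$ and $\lambda_0$, with $\omega(\delta)\to0$ as $\delta\to0$, such that
$$\osc_{\Omega\cap B_{\delta r_0}(X_0)}\bu\le\omega(\delta)\qquad\text{for all }X_0=(x_0,r_0)\in\partial K,\ r_0>0 .$$
\end{lem}

\begin{proof}
{\bf Step 1. An $H^1$ bound.} Since $0<A\le\rho_0$ and $\nabla(\rho\bu)=A\,D^2\phi$, we have
$$|\nabla(\rho\bu)|^2\le\rho_0\cQ,\qquad |A\nabla P|^2\le\rho_0\cQ .$$
Multiply \eqref{boch} by $\eta^2$, where $\eta$ is an axially symmetric cut-off vanishing near the edges. By \eqref{bdry} and Young's inequality,
$$\int_\Omega\eta^2\cQ\,r\,dxdr\le C\int_\Omega|\nabla\eta|^2r\,dxdr+C\int_\Gamma\eta^2\kappa\,r\,dl .$$
By zero capacity the restriction at the edges can be dropped. By convexity $\int_\Gamma\kappa\,dl\le\pi$. A cut-off between the discs $B_{r_0/4}(X_0)$ and $B_{r_0/2}(X_0)$ therefore gives
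\begin{equation}\label{H1}
\int_{\Omega\cap B_{r_0/4}(X_0)}|\nabla(\rho\bu)|^2dxdr\le C .
\end{equation}

{\bf Step 2. A good arc.} By Lemma \ref{subsonic}, in suitable orthonormal coordinates $(y_1,y_2)$ centred at $X_0$, the meridian of $\partial K$ is a graph with Lipschitz constant $L\in[1,C]$, in a neighbourhood of fixed size. Let
$$R_t=\{|y_1|<t,\ |y_2|<2Lt\},\qquad \Sigma_t=\Omega\cap\partial R_t .$$
Let $\delta$ be small. For $t\le\sqrt\delta\,r_0$, the set $\Sigma_t$ is a single arc of length at most $Ct$, and $R_t$ lies in $B_{r_0/4}(X_0)$ and meets at most one face. By \eqref{H1} and the Cauchy--Schwarz inequality,
$$\int_{\delta r_0}^{\sqrt\delta r_0}\Big(\osc_{\Sigma_t}\rho\bu\Big)^2\frac{dt}t\le C .$$
So we can fix $t\in(\delta r_0,\sqrt\delta r_0)$ such that the endpoints of $\Sigma_t$ are not edge points and $\osc_{\Sigma_t}\bu\le\omega_1(\delta)$. Here $\omega_1(\delta)\to0$, independently of $\lambda$.

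On $\Gamma$ we have $\bu=\lambda(\cos\theta,\sin\theta)$, where $\theta\in[-\frac\pi2,\frac\pi2]$ is monotone. If both endpoints of $\Sigma_t$ lie on $\Gamma$, then $\theta$ varies by at most $C\omega_1$ between them. If one endpoint lies on a face and the other on $\Gamma$, then $u=0$ at the first, so $\cos\theta\le C\omega_1$ at the second. By monotonicity the same bound holds from there to the edge. If both lie on a face, $R_t$ does not meet $\Gamma$. In all cases
\begin{equation}\label{oscb}
\osc_{\Sigma_t\cup(\Gamma\cap R_t)}\bu\le C\omega_1(\delta).
\end{equation}

{\bf Step 3. The maximum principle.} We apply Lemma \ref{mp} in the solid of revolution generated by $\Omega\cap R_t$. If $R_t$ meets a face, then $u=0$ on that face and at an endpoint of $\Sigma_t$. So \eqref{lin} and \eqref{oscb} give $\osc_{\Omega\cap R_t}u\le C\omega_1$.

To control $v$, we use
$$\zeta=(x-\xi)u+rv-\phi,$$
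with $\xi=\pm1$ if $R_t$ meets the face $x=\pm1$, and $\xi=x_0$ otherwise. On that face $\zeta_x=(x-\xi)u_x+ru_r=0$. In $\Omega\cap R_t$ we have $\zeta=r_0v-\phi(X_0)+O(t)$. Applying Lemma \ref{mp} to $\pm\zeta$ gives $\osc_{\Omega\cap R_t}v\le C\omega_1+C\sqrt\delta$. Since $B_{\delta r_0}(X_0)\subset R_t$, the lemma follows.
\end{proof}

\subsection{The curvature and the smooth fit condition}

\begin{lem}\label{curv}
(1) $\kappa\ge1/C$ on $\Gamma$ and $b\ge1/C$, and $\Gamma$ leaves the faces tangentially.

(2) For each $a<1$ there is $C_a$, independent of $\lambda$ and of $U\in I$, such that $\kappa\le C_a$ on $\Gamma_a=\Gamma\cap\{|x|\le a\}$, and $\sigma\le C_a\dist(X,\Gamma_a)$ in $\Omega$.
\end{lem}

\begin{proof}
(1) On $\Gamma$ we have $\sigma=0$ and $\partial_n\sigma=2\lambda^2\kappa$. So \eqref{hull} gives $\kappa\ge1/C$.

Let $X_0\in\Gamma$ with $r_0\le f(0)/2$. By concavity $|f'(x_0)|\ge f(0)/2$, so $|v(X_0)|\ge1/C$. By Lemma \ref{cont} there is $\delta\geq1/C$ such that $|v|\ge1/C$ in $B\setminus K$, where $B$ is the three-dimensional ball of radius $\delta r_0$ about $X_0$. By \eqref{Lq}, $\cL\sigma\le-1/(Cr_0^2)$ in $B\setminus K$. The function
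$$\underline\sigma=\varepsilon r_0^{-2}\big(\delta r_0\,n(X_0)\cdot(X-X_0)-|X-X_0|^2\big)$$
is nonpositive on $\partial B$ and on $K$, and $\cL\underline\sigma\ge-C\varepsilon r_0^{-2}$. For a fixed small $\varepsilon$ we get $\sigma\ge\underline\sigma$. Comparing normal derivatives at $X_0$ gives $\kappa(X_0)\ge1/(Cr_0)$. If $b<f(0)/2$, it follows that
$$\pi\ge\int_\Gamma\kappa\,dl\ge\frac1C\int_b^{f(0)/2}\frac{dr}r .$$
Thus $b\ge1/C$. Lemma \ref{cont} now applies at the edges. There $u=0$ and $q=\lambda$, so the tangent of $\Gamma$ is vertical.

(2) In this part the constants may depend on $a$. Let $X_0\in\Gamma_a$. By Lemma \ref{cont} there is a meridian disc $B_s(X_0)$, with $s\geq1/C$, which avoids the faces and in whose fluid part $q\ge\lambda_0/2$ and $r\geq1/C$. In $G=\Omega\cap B_s(X_0)\cap\{\psi<\delta\}$ consider
$$\Theta=\alpha\log(1+N\psi)+s^{-2}|X-X_0|^2,\qquad k=\frac N{1+N\psi}.$$
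Take $N\ge1/\delta$ with $\alpha\log(1+N\delta)\ge1$. Then $\sigma\le\Theta$ on $\partial G$, and $k\ge1/(2\delta)$ in $G$. At an interior maximum of $\sigma-\Theta$ we have $\nabla\sigma=\nabla\Theta$. By \eqref{Lq} and \eqref{nondiv}, at such a point
$$-C(1+\alpha^2k^2)\le\cL\sigma\le\cL\Theta\le-\alpha k^2/C+C\alpha k+C .$$
This is impossible if we choose first $\alpha$ and then $\delta$ small. Hence $\sigma\le\Theta$ in $G$, which gives both assertions.
\end{proof}

\begin{lem}\label{face}
In $\overline\Omega$ we have $1-q^2\ge C^{-1}\min\{1,\dist(X,\overline\Gamma)^2\}$.
\end{lem}

\begin{proof}
By \eqref{hull} and symmetry it suffices to consider $x\ge1$ and $r<b$. We first bound $u$ on the plane $x=1$. It vanishes for $r\le b$. By Lemma \ref{cont}, $|u|\le\frac12$ for $b\le r\le b+\delta$, with $\delta\geq1/C$. Since $\kappa\ge1/C$, the points of the plane with $r\ge b+\delta$ are at distance at least $1/C$ from $K$, and \eqref{hull} applies to them. Thus $|u|\le1-1/C$ on the plane. By \eqref{lin} the same holds in $\{x\ge1\}$, and so $c^2-u^2\ge1/C$ there.

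Extend $\phi$ from $\{x\geq1\}$ evenly across $x=1$. This gives a smooth solution off the set $Z=\{x=1,\ r\ge b\}$. For $N$ large, $g=b^2-r^2+N(x-1)^2$ satisfies $\cL g\ge0$, and $g\le0$ on $Z$. By Lemma \ref{interior}, $1-q^2\ge1/C$ on and outside a fixed large sphere about $e_x$. The maximum principle inside this sphere gives $1-q^2\ge g/C$, which proves the lemma.
\end{proof}

\section{The existence of the sonic solution}

\begin{prop}\label{limit}
Let $U_k\to U\in(0,1)$ and $\lambda_k\uparrow1$. A subsequence of $(K_{U_k,\lambda_k},\psi_{U_k,\lambda_k})$ converges to a solution of the FBP with speed $U$ which has properties (1)--(3) of Theorem \ref{the1}. The bodies converge in Hausdorff distance, and the stream functions converge locally uniformly.
\end{prop}

\begin{proof}
Parametrize the free boundaries by arclength. Their lengths are bounded above and below. By Lemmas \ref{cont} and \ref{curv}, the tangent angles $\theta_k$ are equicontinuous and decrease from $\frac\pi2$ to $-\frac\pi2$, with $\theta_k'\le-1/C$. Along a subsequence the curves converge in $C^1$. The limit angle is strictly decreasing, so the limit curve is a graph over $(-1,1)$. Properties (1) and (2) follow from Lemma \ref{curv}.

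Near the closures of the free boundaries the velocities are equicontinuous, by Lemma \ref{cont}. Away from them, Lemma \ref{face} makes the potential equation uniformly elliptic. There the interior estimates of \cite{GT}, with reflection at the faces, bound all derivatives. So the velocities converge to a field $\bu$ which is continuous in $\overline\Omega$ and solves \eqref{euler} outside $K$.

In the limit $q=1$ on $\overline\Gamma$, and $q<1$ elsewhere by Lemma \ref{face}. Hence $\bu$ is analytic outside $K$. Lemma \ref{interior} gives $\bu\to Ue_x$ at infinity. The two-sided bound in (3) follows from \eqref{hull} and Lemma \ref{curv}(2).
\end{proof}

\subsection{Uniqueness of the sonic solution}

The following lemma replaces Hopf's lemma on the sonic boundary. Starred quantities refer to $\psi_*$.

\begin{lem}\label{hopf}
Let $(K_*,\psi_*)$ be any solution of the FBP. Let $\psi$ be locally Lipschitz in $\overline{\Omega_*}$, with $|\nabla\psi|\le r$, and solve \eqref{eq} weakly in $\Omega_*$. If $\psi\ge\psi_*$ in $\Omega_*$, with equality at some point of $\Omega_*\cup\Gamma_*$, then $\psi\equiv\psi_*$ in $\Omega_*$.
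\end{lem}

\begin{proof}
Put $z=\psi-\psi_*$, $W=V[\psi]-V[\psi_*]$ and $\mathcal E=W\cdot\nabla z$. By \eqref{mono} and \eqref{lip}, $z$ solves a linear equation in divergence form which is locally uniformly elliptic in $\Omega_*$. So either $z\equiv0$ or $z>0$ in $\Omega_*$. Assume the latter, and let $X_0\in\Gamma_*$. We show that $z(X_0)>0$.

Normalize $\phi_*(X_0)=0$. Then $(\phi_*,\psi_*)$ is a $C^1$ chart, mapping a neighbourhood of $X_0$ in $\Omega_*\cup\Gamma_*$ onto a half-disc. We work in this neighbourhood, where $r$ and $q_*$ are bounded below.

{\bf Step 1.} For every Lipschitz $\varphi\ge0$ supported in the chart, not necessarily vanishing on $\Gamma_*$, we claim that
\begin{equation}\label{super}
\int_{\Omega_*}W\cdot\nabla\varphi\ge0 .
\end{equation}
Test $\dv W=0$ with $\varphi\min\{1,\psi_*/\delta\}$. Since $|V[\psi]|\le1$, we get
$$\int W\cdot\nabla\varphi=-\lim_{\delta\to0}\frac1\delta\int_{\{\psi_*<\delta\}}\varphi\,W\cdot\nabla\psi_*\ge\liminf_{\delta\to0}\frac1\delta\int_{\{\psi_*<\delta\}}\varphi\,(q_*-1)|\nabla\psi_*| .$$
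The right-hand side is zero, because $q_*\to1$ on $\Gamma_*$.

{\bf Step 2.} Let $\beta$ be the angle between $\bu$ and $\bu_*$. Then
$$\mathcal E=r\Big[(q-q_*)\big(j(q)-j(q_*)\big)+\big(qj(q_*)+q_*j(q)\big)(1-\cos\beta)\Big],$$
while $|W\cdot\nabla\phi_*|=qq_*|\sin\beta|$. Hence $|W\cdot\nabla\phi_*|^2\le C\mathcal E$.

Take a cut-off $\eta=\eta_1(\phi_*)\eta_2(\psi_*)$ in the chart, with $\eta_1=\eta_2=1$ near $0$. The support of $\eta_1\eta_2'$ is compact in $\Omega_*$. On it, $|W|^2\le C\mathcal E$ by \eqref{mono} and \eqref{lip}. Thus $|W\cdot\nabla\eta|\le C\sqrt{\mathcal E}$ everywhere. With $\varphi=\eta^2/(z+\varepsilon)$, \eqref{super} gives
$$\int\frac{\eta^2\mathcal E}{(z+\varepsilon)^2}\le2\int\frac{\eta\,W\cdot\nabla\eta}{z+\varepsilon}\le C\Big(\int\frac{\eta^2\mathcal E}{(z+\varepsilon)^2}\Big)^{1/2}.$$
Letting $\varepsilon\to0$ and using \eqref{mono}, we obtain $\int\eta^2|\nabla\log z|^2<\infty$.

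{\bf Step 3.} By Fubini's theorem there is a small half-circle about $X_0$ in the chart along which $|\nabla\log z|$ is square integrable. On it $\log z$ is bounded, so $z\ge m>0$. In \eqref{super} take $\varphi=(m-z)_+$ inside this half-circle and $\varphi=0$ outside. Then the integral of $\mathcal E$ over $\{\varphi>0\}$ is nonpositive. By \eqref{mono}, $\varphi\equiv0$, and so $z(X_0)\ge m$.
\end{proof}

\begin{thm}\label{comp}
Let $(K_*,\psi_*)$ solve the FBP with speed $U$. Let $\psi$ be a subsonic-sonic flow with speed $U'\ge U$ past a body $K\subset\{|x|\le1\}$. Then $K\subset K_*$ and $\psi\ge\psi_*$. If $K$ meets $\Gamma_*$, then $K=K_*$, $\psi=\psi_*$ and $U'=U$.
\end{thm}

\begin{proof}
The function $\psi^t(X)=t^2\psi(X/t)$ is a flow past $tK$ with speed $U'$. Suppose that $tK\subset K_*$. By Lemma \ref{far}, $(\psi_*-\psi^t-\varepsilon)_+$ has compact support in $\Omega_*$. Using it as a test function, we get $\psi^t\ge\psi_*$ from \eqref{mono}.

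The origin is an interior point of $K_*$. Let $t_0$ be the largest number in $(0,1]$ such that $tK\subset K_*$ for all $t\le t_0$. If $t_0<1$, then $t_0K$ meets $\partial K_*$ at a point with $|x|\le t_0$, that is, at a point of $\Gamma_*$. Lemma \ref{hopf} gives $\psi^{t_0}=\psi_*$ in $\Omega_*$. Since $\psi^{t_0}$ is positive outside $t_0K$ and off the axis, it follows that $\Gamma_*\subset t_0K\subset\{|x|\le t_0\}$. This is false, so $t_0=1$.

If $K$ meets $\Gamma_*$, the same lemma gives $\psi=\psi_*$ in $\Omega_*$. Hence $U'=U$ and $\partial K_*\subset K$. As the complement of $K$ is connected, $K=K_*$.
\end{proof}

Applying Theorem \ref{comp} in both directions shows that the solution of the FBP is unique. We denote it by $(K_U,\psi_U)$, and its free boundary by $\Gamma_U$.

\section{The critical Mach number}

\begin{lem}\label{lower}
For each $U'\in(0,U)$ there is a subsonic-sonic flow past $K_U$ with speed $U'$.
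\end{lem}

\begin{proof}
Let $I$ contain $U$ and $U'$, and write $\psi=\psi_{U,\lambda}$ and $K=K_{U,\lambda}$. Define $J'$, $D'$ and the norm $\|\cdot\|'$ with $U'$ in place of $U$, keeping the same $F$. Let $\psi'$ minimize $\int rD'(\nabla\psi'/r)$ among the functions with $0\le\psi'\le J'r^2/2$ that vanish on $K$. It solves the truncated equation in $\Omega$.

The competitor $(J'/J)\psi$ has $|\nabla\psi|J'/(Jr)\le J'/J<1$. Hence $\|\psi'\|'$ is bounded independently of $\lambda$ near $1$. Outside a large ball $\psi\ge J'r^2/2$. So the comparison principle for the truncated equation gives $\psi'\le\psi$.

In particular $q'\le\lambda$ on $\Gamma$. The interior gradient estimate on discs of radius $\frac12\min\{r,\dist(X,K)\}$ shows that $q'$ is bounded. As in Section 2.3, the flow is smooth across the axis and up to the faces, and $\bu'\to U'e_x$. The argument of Lemma \ref{subsonic} then gives $q'\le\lambda$ everywhere.

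Lemma \ref{interior} now applies to $\psi'$. As $\lambda\to1$, a subsequence converges locally uniformly, and smoothly outside $K_U$, to the required flow.
\end{proof}

\begin{lem}\label{family}
The pair $(K_U,\psi_U)$ depends continuously on $U$. The functions $h(U)$ and $\vol K_U$ are strictly decreasing. They tend to $\infty$ as $U\to0$ and to $0$ as $U\to1$.
\end{lem}

\begin{proof}
Let $U_k\to U$. By Proposition \ref{limit} and uniqueness, we can choose $\lambda_k\uparrow1$ such that $(K_{U_k,\lambda_k},\psi_{U_k,\lambda_k})$ is within $1/k$ of $(K_{U_k},\psi_{U_k})$, the stream functions being compared on $B_k$. For the same reason this sequence converges to $(K_U,\psi_U)$. This proves continuity.

If $U'>U$, Theorem \ref{comp} shows that $K_{U'}$ is contained in $K_U$ and does not meet $\Gamma_U$. This proves strict monotonicity.

Next fix $R>0$, and let $\eta$ be a cut-off equal to $1$ on $[-1,1]\times[0,R]$. For $U$ small and $\lambda\ge\frac12$,
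$$-H(\lambda)\vol K_{U,\lambda}\le\cJ_E\big((1-\eta)\psi_\infty\big)\le C(\gamma,R)J^2-H(\lambda)R^2 .$$
Letting $\lambda\to1$ and then $U\to0$ gives $\liminf\vol K_U\ge R^2$. So $\vol K_U$ and $h(U)$ tend to infinity.

Finally, the inequality $\cJ_E(\psi_{U,\lambda})\le0$, together with \eqref{D} and $H(\lambda)-H(U)\le1-U$, gives in the limit $\lambda\to1$
$$\int_{\{r>0\}\setminus K_U}\frac{|\nabla\psi_U-Jre_r|^2}r\,dxdr\le2\rho_0(1-U)\vol K_U .$$
As $U\uparrow1$, the bodies decrease to a convex set $K_1$. A subsequence of $\psi_U$ converges locally uniformly to a continuous function $\psi_1$ which vanishes on $K_1$ and on the axis. By the last inequality, $\psi_1=r^2/2$ outside $K_1$. Hence $\partial K_1$, and so $K_1$, lies on the axis. Thus $h(U)$ and $\vol K_U$ tend to zero.
\end{proof}

\section{The proof of the main results}

{\bf Proof of Theorem \ref{the1}.} Existence and properties (1)--(3) follow from Proposition \ref{limit} with $U_k=U$. Uniqueness follows from Theorem \ref{comp}.

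\medskip
{\bf Proof of Theorem \ref{the2}.} Assertion (1) is contained in Theorem \ref{comp}. In (2), flows with $U'\le U$ exist by Theorem \ref{the1} and Lemma \ref{lower}. Flows with $U'>U$ are excluded by the last statement of Theorem \ref{comp}. Assertion (3) is Lemma \ref{family}.

For (4), let $h(U)=h$. By (2), $K_U$ is a competitor with critical speed $U$. Let $K$ be any competitor with $U_{cr}(K)\ge U$. If $K$ admitted a flow with speed $U'>U$, then $K\subset K_{U'}$, and its radius would be at most $h(U')<h$. Hence $U_{cr}(K)=U$, and there are flows $\psi_k$ past $K$ with speeds $U_k\to U$. By Theorem \ref{comp}, $K\subset K_{U_k}$ and $\psi_k\ge\psi_{U_k}$.

Along a subsequence $\psi_k\to\psi$ locally uniformly. By Lemma \ref{family}, $K\subset K_U$ and $\psi\ge\psi_U$. For a cut-off $\eta\ge0$ compactly supported in $\{r>0\}\setminus K$,
$$\int\eta\,(V[\psi_k]-V[\psi_l])\cdot\nabla(\psi_k-\psi_l)=-\int(\psi_k-\psi_l)(V[\psi_k]-V[\psi_l])\cdot\nabla\eta\to0 .$$
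By \eqref{mono} the gradients converge in $L^2_{loc}$. So $\psi$ solves \eqref{eq} weakly outside $K$, and it is positive there by Harnack's inequality.

The body $K$ has radius at least $h$, so it contains the point $(0,h)\in\Gamma_U$, where $\psi=\psi_U=0$. Lemma \ref{hopf} gives $\psi=\psi_U$ outside $K_U$. As in the proof of Theorem \ref{comp}, it follows that $K=K_U$.

For the volume constraint, the same argument gives $U_{cr}(K)=U$ and $K\subset K_U$. A compact subset of the convex body $K_U$ with the same volume equals $K_U$. This completes the proof. \qed

\end{document}
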